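\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{\bf Saari's Conjecture for the Planar Four-Body Problem with Generic Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We prove Saari's conjecture for the planar Newtonian four-body problem for all positive masses outside an explicitly described algebraic hypersurface: a solution with constant moment of inertia is a relative equilibrium. We first show that the shapes of a counterexample lie on an algebraic curve. At each point at infinity of this curve the bodies split into uniformly rotating clusters, and this determines the product of the energy and the squared angular momentum. Two different splittings must occur, which is a condition on the masses. No computer calculation is used.\\

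{\bf AMS Subject Classification} 70F10, 70F15, 34M35, 12J25.

\section{Introduction}

Saari's conjecture \cite{saari} dates from 1970. It asserts that {\it a solution of the Newtonian $N$-body problem whose moment of inertia about the center of mass does not vary is a relative equilibrium.}

The three-body case is settled. McCord \cite{mccord} treated three equal masses in the plane, and Moeckel \cite{moeckel1,moeckel2} gave computer-assisted proofs for all positive masses in all dimensions. For general $N$ the conjecture is known for special kinds of motion: collinear ones, by Diacu, P\'erez-Chavela and Santoprete \cite{dps}, and those of elliptical type, by Yu and Zhang \cite{yz}. Versions for restricted problems were proved by Roberts and Melanson \cite{rm} and by Zhou \cite{zhou}. Schmah and Stoica \cite{ss} proved an analogue for generic vector fields, which does not decide the Newtonian case. Roberts \cite{roberts} found five-body counterexamples with one negative mass. A general proof was announced in the preprint \cite{tibboel}; later work such as \cite{mc} still treats the problem as open, and we do not use that preprint.

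For four bodies in the plane, Mitra and Cao \cite{mc} have recently given a computer-assisted proof when all masses are equal. Here we prove the planar four-body conjecture for almost all masses.

Let $q_1,\ldots,q_4\in\mathbb{R}^2$ be the positions of four bodies with masses $m_j>0$ and $\sum m_jq_j=0$. Put $r_{jk}=|q_j-q_k|$ and
\[
I=\sum_j m_j|q_j|^2,\qquad U=\sum_{j<k}\frac{m_jm_k}{r_{jk}} .
\]
Newton's equations $m_j\ddot q_j=\partial U/\partial q_j$ conserve the energy $H=\frac12\sum m_j|\dot q_j|^2-U$ and the angular momentum $J=\sum m_j\det(q_j,\dot q_j)$. Since $\ddot I=4H+2U$, a solution with constant $I$ satisfies
\begin{equation}\label{virial}
\sum m_j|\dot q_j|^2=U=-2H .
\end{equation}

{\bf Definition.} A collision-free solution, defined on some time interval, is a {\it relative equilibrium} if it is a uniform rotation of a fixed configuration about the center of mass.\\

Our proof uses complex coordinates $z,w$ and graphs of small differences in the manner of Albouy and Kaloshin \cite{ak}. The passage to the algebraic closure of an orbit, and the continuation of expansion coefficients along a divisor (Lemma \ref{moving}), were used for equal masses in \cite{mc}; some of the limit equations in that lemma also appear there. As in \cite{yz}, it is essential that the terms of $U$ are positive on the real solution. The new step is to compare the values which $UJ^2$ is forced to take at different points at infinity.

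\textbf{Section 2} lists these values. \textbf{Section 3} states the results. \textbf{Section 4} contains the analysis at infinity, and \textbf{Section 5} deduces the results from it.

\section{Critical Values at Infinity}

We impose the following inequalities, for all distinct $i,j,k,l$:
\begin{equation}\tag{H}
\begin{gathered}
m_i\neq m_j,\qquad m_im_j\neq m_km_l,\\
m_i^{-1/2}\neq m_j^{-1/2}+m_k^{-1/2},\qquad m_i(m_j+m_k)^2\neq (m_jm_k)^{3/2}.
\end{gathered}
\end{equation}
A pair $e=jk$ of bodies is called an {\it edge}. Put
\[
M_e=m_j+m_k,\qquad \mu_e=m_jm_k/M_e,\qquad c_e=m_jm_kM_e^{-1/3}.
\]
A {\it cluster graph} is a single edge, a pair of disjoint edges, or a triangle. To each of these thirteen graphs $\Gamma$ we attach a set $\Sigma_\Gamma$ of positive numbers.

If $\Gamma=\{e\}$, then $\Sigma_\Gamma=\{c_e^3\}$.

If $\Gamma$ consists of two disjoint edges $e,f$, then $\Sigma_\Gamma$ consists of
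\begin{equation}\label{twobin}
(c_e+\nu^{2/3}c_f)(c_e+\nu^{-1/3}c_f)^2,\qquad \nu=\tfrac12,\ 1,\ 2 .
\end{equation}

If $\Gamma$ is a triangle, say on the bodies $1,2,3$, put $M=m_1+m_2+m_3$. Then $\Sigma_\Gamma$ consists of the positive real numbers among
\begin{gather}
(m_2m_3+m_1m_3+m_1m_2)^3/M,\label{lag}\\
(m_2m_3d_1^2+m_1m_3d_2^2+m_1m_2d_3^2)^3/M,\label{eul}\\
\big(m_i(m_j+m_k)^2\pm(m_jm_k)^{3/2}\big)^2/(m_j+m_k),\qquad\{i,j,k\}=\{1,2,3\}.\label{con}
\end{gather}
In (\ref{eul}), $(d_1,d_2,d_3)$ runs over the complex solutions of
\begin{equation}\label{quintic}
d_1+d_2+d_3=0,\qquad \epsilon_id_i^{-2}-d_i=\kappa m_i\quad(i=1,2,3),
\end{equation}
with $\epsilon_i=\pm1$ and $\kappa\neq0$. There are finitely many. Indeed, the ratios of the $d_i$ satisfy $\det(\epsilon_id_i^{-2},d_i,m_i)=0$, which is Euler's quintic with signs. This equation is nontrivial because its left side has a pole at $d_1=0$, and the ratios determine $d_i^3$.

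Most of these numbers are values of $-2HJ^2$ for uniformly rotating clusters that are infinitely far apart. They are complex relatives of the critical values at infinity of Albouy \cite{albouy}.

\section{Main Results}

\begin{theorem}\label{generic}
There is a nonzero homogeneous polynomial $P\in\mathbb{Z}[m_1,m_2,m_3,m_4]$ with the following property. If the masses are positive and $P(m_1,m_2,m_3,m_4)\neq0$, then every solution of the planar Newtonian four-body problem with constant moment of inertia is a relative equilibrium.
\end{theorem}

In particular, Saari's conjecture for four bodies in the plane holds on an open dense set of masses of full measure. The next theorem describes the excluded masses.

\begin{theorem}\label{explicit}
Let the masses satisfy {\rm(H)}. If a planar solution has constant moment of inertia and is not a relative equilibrium, then
\[
-2HJ^2\in\Sigma_\Gamma\cap\Sigma_{\Gamma'}
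\]
for two different cluster graphs $\Gamma,\Gamma'$. Hence Saari's conjecture holds whenever the thirteen sets $\Sigma_\Gamma$ are pairwise disjoint.
\end{theorem}

\begin{corollary}\label{zero}
If the masses satisfy {\rm(H)}, no planar solution with zero angular momentum has constant moment of inertia.
\end{corollary}

{\bf Remark.} No periodicity, symmetry or smallness is assumed, and the finiteness of four-body central configurations is not used. We do not settle the conjecture for the excluded masses, which include the equal masses of \cite{mc}. Nor do we treat spatial motions or five or more bodies.

\section{Some Lemmas}

Throughout this section the masses satisfy (H), and $q(t)$ is a solution with constant $I$ which is not a relative equilibrium. Some $r_e$ is then nonconstant, since a rigid planar motion has the constant angular velocity $J/I$.

Regard $q_j$ as a complex number $z_j$, and let $w_j$ be its conjugate. Put
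\[
z_{jk}=z_j-z_k,\quad w_{jk}=w_j-w_k,\quad s_e=r_e^2=z_ew_e,\quad \lambda_e=r_e^{-3},\quad u_{jk}=\frac{m_jm_k}{r_{jk}}.
\]
The vectors $z,w$ lie in $\V=\{x\in\C^4:\sum m_jx_j=0\}$, which carries the bilinear form $\langle x,y\rangle=\sum m_jx_jy_j$. With $(Ax)_j=\sum_{k\ne j} m_k\lambda_{jk}(x_j-x_k)$, Newton's equations and (\ref{virial}) give
\begin{gather}
\ddot z=-Az,\qquad \ddot w=-Aw,\qquad \langle Az,w\rangle=\sum_e u_e=U,\label{newton}\\
\langle z,w\rangle=I,\qquad \langle\dot z,w\rangle=-\langle z,\dot w\rangle=iJ,\qquad\langle\dot z,\dot w\rangle=U.\label{gram}
\end{gather}
Exchanging $z$ and $w$ only changes the sign of $J$. ``By symmetry'' refers to this exchange and to relabelling of the bodies.

Let $Y\subset\mathbb{P}(\V)\times\mathbb{P}(\V)$ be the Zariski closure of the analytic curve $t\mapsto([z],[w])$. It is irreducible. The functions $z_jw_k/I$ are affine coordinates on the complement of the hyperplane section
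\[
\Delta=Y\cap\{\langle z,w\rangle=0\}
\]
in the Segre embedding. Hence $\dim Y\geq1$, and $\Delta$ is nonempty and of pure codimension one. Consider the fields of meromorphic functions of $t$
\[
\K_0=\C(z_jw_k,\,r_e),\qquad \K=\K_0(\dot z_e/z_e,\,\dot w_e/w_e).
\]
The first is a finite extension of $\C(Y)$. The second is closed under $d/dt$.

\begin{lemma}\label{finite}
The extension $\K/\K_0$ is finite.
\end{lemma}
{\bf Proof of Lemma \ref{finite}:}

Put $\alpha_e=\dot z_e/z_e$ and $\beta_e=\dot w_e/w_e$. If the lemma fails, there is a non-archimedean absolute value on $\K$, trivial on $\K_0$, for which the largest element $\ell$ among the $\alpha_e,\beta_e$ has $|\ell|>1$.

We have $\dot u_e=-\frac12(\alpha_e+\beta_e)u_e$, and $\dot\alpha_e+\alpha_e^2$ and $\dot\beta_e+\beta_e^2$ lie in $\K_0$. So the $n$-th derivative of $u_e$ is a polynomial of degree $n$ in the $\alpha$'s and $\beta$'s over $\K_0$. Its top-degree part is the $n$-th derivative of $u_e[(1+\alpha_e\xi)(1+\beta_e\xi)]^{-1/2}$ at $\xi=0$. Divide $d^nU/dt^n=0$ by $\ell^n$ and pass to the residue field. We obtain the power series identity
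\[
\sum_e u_eP_e(\xi)^{-1/2}=U,
\]
where the $P_e$ are polynomials, not all constant, with $P_e(0)=1$. The sum of the terms with $P_e\neq1$ is constant and vanishes at every place over $\xi=\infty$, so it is zero. At $\xi=0$ this says that a nonempty sum of some $u_e$ vanishes in $\K_0$. But $u_e>0$ for real $t$.\fin

Let $\tilde Y$ be the normalization of $Y$ in $\K$. An {\it end} is a prime divisor of $\tilde Y$ lying over a component of $\Delta$. It defines a discrete absolute value on $\K$, trivial on $\C$. {\it From now on $|\cdot|$ denotes this absolute value}, which we also call the size, and $\|\cdot\|$ is the associated maximum norm. We write $f=O(c)$ if $|f|\leq c$, and $f=o(c)$ if $|f|<c$. We write $f\sim g$ if $|f-g|<|g|$, and $f\to c$ if $|f|\le1$ and $c$ is the residue of $f$.

Choose coordinates $z_*$ of $z$ and $w_*$ of $w$ for which $R^2=|z_*w_*|$ is maximal. Then $R>1$. There are three kinds of {\it quantities}: elements of $\K$, elements of $z_*\K$ ({\it $z$-quantities}), and elements of $w_*\K$ ({\it $w$-quantities}). We keep track of the kind, which is preserved by $d/dt$, and define sizes by $|z_*|=|w_*|=R$. Let $\hat z,\hat w$ be the residues of $z/z_*$ and $w/w_*$. They represent the generic point of the component of $\Delta$, and $\langle\hat z,\hat w\rangle=0$. Put
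\[
\Lambda=\max(\|\dot z\|,\|\dot w\|)/R,\qquad L=\max_e|\lambda_e| .
\]
An edge is {\it shortest} if $|\lambda_e|=L$. Since $|U|=1$, we have $L\geq1$, and $L=1$ if there is only one shortest edge.

An end is {\it fixed} if $|\dot f|<\Lambda$ for all $f\in\K$ with $|f|=1$, and {\it moving} otherwise. A nonzero quantity $f$ is {\it free} if $|\ddot f|<\Lambda^2|f|$.

\begin{lemma}\label{calculus}
At every end, $|\dot f|\leq\Lambda|f|$ for every quantity $f$. At a moving end, one of the ratios $z_j/z_*$, $w_j/w_*$ has a derivative of size $\Lambda$. If $\dim Y=1$, every end is fixed.

At a fixed end put $\alpha=\dot z_*/z_*$, $\beta=\dot w_*/w_*$ and $\gamma=\alpha+\beta$. Then the following hold for nonzero quantities.
\begin{enumerate}
\item[\rm(a)] $\dot f/f$ modulo $o(\Lambda)$ and $\ddot f/f$ modulo $o(\Lambda^2)$ depend only on the kind and size of $f$. If $f\in\K$ and $|f|=R^{2n}$, then $\dot f/f=n\gamma+o(\Lambda)$.
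\item[\rm(b)] If $|\gamma|<\Lambda$, then $|\alpha|=\Lambda$, and $\ddot f/f\sim\alpha^2$ for all $z$- and $w$-quantities.
\item[\rm(c)] If $\Lambda=1$, define $\sigma(f)$ by $\dot f/f\to\sigma(f)$. Then $\ddot f/f\to\sigma(f)^2$.
\item[\rm(d)] If $|\gamma|=\Lambda>1$, there is $T\in\K$ with $|T|=1/\Lambda$ such that, if $T\dot f/f\to a(f)$, then $T^2\ddot f/f\to a(f)(a(f)-1)$. Moreover $|f|=|T|^{a(f)}$ for $f\in\K$.
\item[\rm(e)] If $\Lambda\geq1$, $f$ is a free $z$-quantity and $g$ is a free $w$-quantity, then $|fg|\leq1$.
\item[\rm(f)] $\Lambda^2\leq L$.
\end{enumerate}
\end{lemma}
{\bf Proof of Lemma \ref{calculus}:}

Let $\tau\in\K$ be a uniformizer. Among the ratios $z_j/z_*$, $w_j/w_*$ choose $\dim Y-1$ functions $f_i$ whose residues are algebraically independent. Then $\tau$ and the $f_i$ are local coordinates at a general point of the end, and
\[
\dot f=\frac{\dot\tau}{\tau}\,\tau\partial_\tau f+\sum_i\dot f_i\,\partial_{f_i}f\qquad(f\in\K).
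\]
The operators $\tau\partial_\tau$ and $\partial_{f_i}$ do not increase sizes, and $|\tau\partial_\tau f|=|f|$ for $f\neq0$ exactly when $|f|\neq1$. Clearly $|\dot f_i|\leq\Lambda$. Taking $f=z_*w_*$ gives $|\dot\tau/\tau|\leq\Lambda$. This proves the bound. It also shows that the end is fixed exactly when all $|\dot f_i|<\Lambda$.

Let the end be fixed. If $f\in\K$ has size $R^{2n}$, then a power of $f(z_*w_*)^{-n}$ is an element of $\K$ of size one, so $\dot f/f=n\gamma+o(\Lambda)$. For $z_*f$ or $w_*f$ one adds $\alpha$ or $\beta$. It follows that $\Lambda=\max(|\alpha|,|\beta|)$. Write $\Lambda=R^{2n_0}$. For any quantity $f$, the same formula applied to $\phi=\dot f/f$ gives
\[
\ddot f/f=\phi^2+\dot\phi=\phi(\phi+n_0\gamma)+o(\Lambda^2).
\]
This yields (a)--(d), with $T=-1/(n_0\gamma)$.

In (e) we have $|\gamma|=\Lambda$ by (b). If $\Lambda=1$, then $\sigma(f)=\sigma(g)=0$, so $|fg|=1$ by (a). If $\Lambda>1$, then $a(f),a(g)\in\{0,1\}$, so $|fg|\leq1$ by (d).

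If $\Lambda^2>L$, then $z_*$ and $w_*$ are free by (\ref{newton}). This contradicts (e) and proves (f).\fin

An edge $jk$ is {\it $z$-small} if $\hat z_j=\hat z_k$, {\it $w$-small} if $\hat w_j=\hat w_k$, and {\it long} if it is neither. A long edge has $|r_e|=R$ and contributes $O(R^{-2})$ to the accelerations. Every shortest edge is small.

A {\it two-point vector} is an element of $\V$ whose coordinates take exactly two values, one on a set $S$ of bodies and one on $S^c$. There are seven, up to scale. If $m(\cdot)$ denotes total mass, the product of two of them is a nonzero multiple of
\[
m(S\cap S')\,m(S^c\cap S'^c)-m(S\cap S'^c)\,m(S^c\cap S').
\]
By (H), {\it two-point vectors are never orthogonal}. By symmetry, every end is therefore of one of four types.
\begin{enumerate}
\item[I.] All small edges belong to $\{12,34\}$.
\item[II.] The edge $12$ is $w$-small, $13$ is $z$-small, the others are long, and $|r_{12}|\leq|r_{13}|$.
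\item[III.] The edges $12$, $34$ are $w$-small, $13$ is $z$-small, and the others are long.
\item[IV.] $\hat w_1=\hat w_2=\hat w_3$.
\end{enumerate}

For types I and III, let $Z,W$ be the coordinates of the center of mass of $12$ relative to that of $34$. For $j\in\{1,2\}$ and $k\in\{3,4\}$,
\begin{equation}\label{jacobi}
z_{jk}=Z+b_jz_{12}-b_kz_{34},\qquad \langle z,w\rangle=\mu_{12}z_{12}w_{12}+\mu_{34}z_{34}w_{34}+\mu ZW .
\end{equation}
Here $\mu>0$, $(b_1,b_2)=(m_2,-m_1)/M_{12}$ and $(b_3,b_4)=(m_4,-m_3)/M_{34}$. The same formula holds for $w_{jk}$. Since $|z_e|,|w_e|\geq|r_e|^2/R$, at an end of type I we have
\begin{equation}\label{kepler}
\frac{\ddot z_e}{z_e},\ \frac{\ddot w_e}{w_e}=-M_e\lambda_e+o(L)\quad(e=12,34),\qquad \ddot Z,\ \ddot W=O(R^{-2}).
\end{equation}
In particular $\Lambda^2\geq L$. At an end of type II,
\begin{equation}\label{adj}
\begin{aligned}
\ddot z_{13}&=-M_{13}\lambda_{13}z_{13}-m_2\lambda_{12}z_{12}+O(R^{-2}),\\
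\ddot w_{12}&=-M_{12}\lambda_{12}w_{12}-m_3\lambda_{13}w_{13}+O(R^{-2}).
\end{aligned}
\end{equation}
As $|\lambda_{12}z_{12}|=LR$ and $|z_{13}|<R$, the first equation gives
\begin{equation}\label{fast}
\Lambda^2|z_{13}|\geq LR,\qquad\text{hence}\qquad\Lambda^2>L .
\end{equation}

\begin{lemma}\label{fixed}
No end of type {\rm II} is fixed. At a fixed end of type {\rm I} we have $\Lambda=|r_{12}|=|r_{34}|=1$, and there are $\omega_e\ne0$ with
\begin{equation}\label{circ}
\sigma(z_e)=-\sigma(w_e)=i\omega_e,\qquad M_e\lambda_e\to\omega_e^2\qquad(e=12,34).
\end{equation}
Moreover, by symmetry one of the following holds:
\begin{enumerate}
\item[\rm Ia.] $|z_{12}|=|W|=R$, while $Z,w_{12},w_{34}$ are $o(R)$;
\item[\rm Ib.] $|z_{12}|=|w_{34}|=R$, while $Z,W,w_{12},z_{34}$ are $o(R)$.
\end{enumerate}
\end{lemma}
{\bf Proof of Lemma \ref{fixed}:}

Letters refer to Lemma \ref{calculus}. The first claim follows from (\ref{fast}) and (f). For type I, (\ref{kepler}) and (f) give $\Lambda^2=L$. If, say, $|r_{12}|<|r_{34}|$, then $|r_{12}|=1$ and $z_{34},w_{34}$ are free, contrary to (e). So $|r_{12}|=|r_{34}|$.

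Suppose $L>1$. Then $u_{12}\sim-u_{34}$, so $M_{12}\lambda_{12}/(M_{34}\lambda_{34})$ has a negative residue. We show that this residue is $1$. If $|\gamma|<\Lambda$, this follows from (b) and (\ref{kepler}). Otherwise (d) applies. The numbers $a=a(z_e)$ and $a'=a(w_e)$ satisfy $a+a'=4/3$ and $a(a-1)=a'(a'-1)$. So $a=2/3$, and $T^2M_e\lambda_e\to2/9$ for both edges. This contradiction gives $L=1$, and (\ref{circ}) follows from (a) and (c).

If $|W|=R$, then $W$ is free. Since $w_{12},w_{34}$ are not free, they are $o(R)$ by (a). Then $\langle\hat z,\hat w\rangle=0$ gives $Z=o(R)$, and we have Ia. The case $|Z|=R$ is symmetric. If $Z$ and $W$ are both $o(R)$, then $|z_ew_e|=1$ gives Ib.\fin

\begin{lemma}\label{moving}
At a moving end, $\hat z$ or $\hat w$ is a two-point vector.
\end{lemma}
{\bf Proof of Lemma \ref{moving}:}

Suppose not. Then the end has type I or II, at most one edge is $z$-small, at most one is $w$-small, and $\Lambda^2\geq L$.

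{\bf Step 1.} {\it A family of complex solutions.}

Let $\tau$ be a local equation of the end at a general point, and write $\Lambda=|\tau|^{-m}$. By Lemma \ref{calculus}, the vector field $\tau^m\,d/dt$ is holomorphic there, is tangent to the end, and moves $(\hat z,\hat w)$. Take an arc through the point, with parameter $\varepsilon$, on which $\tau=\varepsilon^2$. From each of its points follow $d/dt$ for the time $\varepsilon^{2m}\xi$. In terms of $\tau/\varepsilon^2$ and the other local coordinates this is a regular initial value problem. Put $z_*=w_*$ at $\xi=0$, and recover $z_*$ and $w_*$ by integrating their logarithmic derivatives.

We obtain complex solutions of (\ref{newton}) and (\ref{gram}), holomorphic in $\xi$ near $0$ and meromorphic in $\varepsilon$. Each of the finitely many nonzero quantities used below has an expansion
\[
f=\varepsilon^n\big(f^0(\xi)+\varepsilon f^1(\xi)+\cdots\big),\qquad |f|=|\varepsilon|^n,\quad f^0(0)\neq0,
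\]
where $|\varepsilon|=|\tau|^{1/2}$. For a $z$- or $w$-quantity put $f^\circ=f^0$ if $|f|=R$, and $f^\circ=0$ if $|f|<R$. Then $\langle z^\circ,w^\circ\rangle=0$, and $([z^\circ],[w^\circ])$ is not constant. In this proof primes denote $d/d\xi$.

{\bf Step 2.} {\it A zero of a distance must be cancelled.}

Choose three of the $z_e$ as coordinates on $\V$, including the $z$-small one if there is one, and do the same for $w$. Divide each by its leading power of $\varepsilon$, and call the resulting six variables $X=X^0+\varepsilon X^1+\cdots$. Let $\varrho=L^{-1/3}$, and define $n_e\geq0$ by $|\varepsilon|^{n_e}=\varrho/|r_e|$.

The contribution of an edge $e$ to the acceleration of a coordinate $f$ has size at most $|\varepsilon|^{n_e}\Lambda^2|f|$. For a long edge this follows from $|f|\geq\varrho^2/R$ and $\Lambda^2\geq\varrho^{-3}$. For a small edge acting on its own coordinates or on a coordinate of size $R$, it follows from $|\lambda_e|\leq|\varepsilon|^{3n_e}\Lambda^2$. The only remaining contributions are the two cross terms of (\ref{adj}), for which it follows from (\ref{fast}). Hence (\ref{newton}) takes the form
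\begin{equation}\label{scaled}
X''=\sum_e\varepsilon^{n_e}F_e(X,\varepsilon),\qquad \sum_e\varepsilon^{n_e}G_e(X,\varepsilon)=\varepsilon^{l}U\quad(l\geq0).
\end{equation}
The functions $F_e,G_e$ are holomorphic near $(X^0(\xi),0)$ as long as $s_e^0(\xi)\neq0$. Also $G_e(X^0,0)=u_e^0$, and the components of $F_e(X^0,0)$ are constant multiples of $z_e^0\lambda_e^0$ or $w_e^0\lambda_e^0$. We claim:

\begin{quote}
$(*)$ Let $X^0$ continue holomorphically along a path ending at $\xi_0$, and let no $s_e^0$ vanish before $\xi_0$. Among the edges with $s_e^0(\xi_0)=0$, let $E$ be the set of those for which $n_e$ takes its least value $n$. Suppose that $n>0$, and that $z_e^0$ and $w_e^0$ vanish at most to first order for $e\in E$. Then $\sum_{e\in E}u_e^0$ grows at most logarithmically at $\xi_0$. In particular, $E$ is not a single edge.
\end{quote}

Indeed, for $j\geq1$ we have $(X^j)''=N(\xi)X^j+g_j$, where $N$ is holomorphic along the whole path and $g_j$ depends on the earlier coefficients. So every $X^j$ continues along the path short of $\xi_0$, and (\ref{scaled}) persists coefficientwise. By induction, $X^j$ is holomorphic at $\xi_0$ for $j<n$. The term $g_n$ grows at most like $(\xi-\xi_0)^{-2}$, so $X^n$ grows at most logarithmically. The coefficient of $\varepsilon^n$ in the second equation of (\ref{scaled}) now gives $(*)$.

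For type I, (\ref{kepler}) shows that $Z^\circ,W^\circ$ are affine in $\xi$. It also shows that for $e=12,34$ both $z_e^0$ and $w_e^0$ solve
\begin{equation}\label{kep0}
f''=-\kappa_e\lambda_e^0f ,
\end{equation}
where $\kappa_e=M_e$ if $|\lambda_e|=\Lambda^2$ and $\kappa_e=0$ otherwise. If $s_e^0$ is constant, then $z_e^0$ and $w_e^0$ are entire without zeros, so they are constants or exponentials $ce^{\pm i\omega\xi}$.

{\bf Step 3.} {\it Type {\rm I} with one small edge.}

Let $12$ be $w$-small and $34$ long. Then $s_{12}^0$ is constant, $z_{34}^0$ and $w_{34}^0$ are affine, and
\[
\mu Z^\circ W^\circ=-\mu_{34}z_{34}^0w_{34}^0,\qquad
s_{jk}^0=(b_jz_{12}^\circ+\ell_k)(W^\circ-b_kw_{34}^0),
\]
where $\ell_k=Z^\circ-b_kz_{34}^0$. Note that $\ell_3\neq\ell_4$.

Suppose $z_{12}^\circ$ is a nonconstant exponential, and say $\ell_3\neq0$. For $j=1,2$ the function $z_{12}^\circ+\ell_3/b_j$ has infinitely many simple zeros. Two of the four functions $z_{12}^\circ+\ell_k/b_j$ share infinitely many zeros only if they coincide. By $(*)$ we must therefore have $\ell_3/b_1=\ell_4/b_2$ and $\ell_3/b_2=\ell_4/b_1$. This gives $m_1=m_2$, contrary to (H).

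Suppose $z_{12}^\circ$ is constant, possibly zero. By $(*)$ the algebraic function $\sum_{e\neq12}u_e^0$ has no pole on any sheet, so it is constant. The inverse square roots of pairwise nonproportional polynomials of degree at most two are linearly independent: the nonsquare ones lie in distinct square classes, and the others give distinct partial fractions. Hence $s_{34}^0$ is constant or proportional to one of the four $s_{jk}^0$.

We show that neither is possible. If $W^\circ$ is proportional to $w_{34}^0$, then $Z^\circ$ is proportional to $z_{34}^0$. Since the end is moving, $z_{12}^\circ\neq0$ and $z_{34}^0$ is nonconstant, so $b_jz_{12}^\circ+\ell_k$ is not proportional to $z_{34}^0$. Otherwise $W^\circ$ is proportional to $z_{34}^0$ but not to $w_{34}^0$. Then $s_{34}^0$ is nonconstant, and $W^\circ-b_kw_{34}^0$ is proportional to neither of its factors.

{\bf Step 4.} {\it Type {\rm I} with two small edges.}

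Let $12$ be $w$-small and $34$ be $z$-small. Then $Z^\circ W^\circ=0$, and by symmetry $Z^\circ=0$. Since the end is moving, $W^\circ/w_{34}^0$ is nonconstant. Now
\[
s_{jk}^0=b_jz_{12}^0(W^\circ-b_kw_{34}^0).
\]
Because $b_1b_2<0$, the ratio $u_{1k}^0/u_{2k}^0$ is an imaginary constant, so these two terms cannot cancel. By $(*)$ it suffices to show that $X^0$ is entire and that some $W^\circ-b_kw_{34}^0$ has a simple zero at which $s_{12}^0s_{34}^0\neq0$. This is clear if $s_{12}^0$ and $s_{34}^0$ are both constant. There are four cases.

(i) If $|r_{12}|\neq|r_{34}|$, then $s_e^0$ is constant for the shorter edge. For the other edge, $z_e^0$ and $w_e^0$ are affine and have no zero by $(*)$. So both $s_e^0$ are constant.

(ii) If $|r_{12}|=|r_{34}|=1$, then $u_{12}^0+u_{34}^0=U$. The energy and angular momentum integrals of (\ref{kep0}) give $((u_e^0)')^2=(u_e^0)^4Q_e(u_e^0)$, where $Q_e$ is a polynomial of degree at most two. If $u=u_{12}^0$ were nonconstant, the nonzero polynomial $u^4Q_{12}(u)$ would be divisible by $(U-u)^4$. This is impossible, so both $s_e^0$ are constant.

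(iii) Let $|r_{12}|=|r_{34}|<1$ and $\Lambda^2=L$. Then $r_{34}^0/r_{12}^0$ is a negative constant. Equation (\ref{kep0}) gives $(s_e^0)'''=-M_e\lambda_e^0(s_e^0)'$ for both edges. Comparing these equations shows that both $s_e^0$ are constant.

(iv) Let $|r_{12}|=|r_{34}|<1$ and $\Lambda^2>L$. Then $X^0$ is affine, and $s_{12}^0$ is proportional to $s_{34}^0$. By (\ref{jacobi}), $\mu ZW\to I$. So $|Z|=1/R$, and $Z^0$ is affine by (\ref{kepler}). As $Z^0W^\circ$ is a nonzero constant, $W^\circ$ is constant and $w_{34}^0$ is not. The two functions $W^\circ-b_kw_{34}^0$ have distinct simple zeros. Neither is a zero of $w_{34}^0$, and at most one is a zero of $z_{34}^0$. This provides the required zero.

{\bf Step 5.} {\it Type {\rm II}.}

Since $\Lambda^2>L$, the functions $h_1=z_{12}^0$, $h_2=w_{13}^0$, $x=z_{14}^0$ and $y=w_{14}^0$ are affine. For the long edges,
\[
s_{23}^0=-h_1h_2,\quad s_{14}^0=xy,\quad s_{24}^0=(x-h_1)y,\quad s_{34}^0=x(y-h_2).
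\]
The relation $\langle z^\circ,w^\circ\rangle=0$ reads
\[
m_2m_3h_1h_2+m_2m_4h_1y+m_3m_4xh_2=m_4(m_1+m_2+m_3)xy .
\]
This bilinear relation is nondegenerate. Since the end is moving, $h_1/x$ and $h_2/y$ are both nonconstant M\"obius functions of $\xi$. The relation shows that they do not vanish together, so $h_1$ and $h_2$ are not proportional. Since $m_1m_4\neq m_2m_3$, it also shows that where one of them equals $1$, the other is not $0$, $1$ or $\infty$. At least one of these two points is finite; call it $\xi_0$. At $\xi_0$ we have $h_1h_2\neq0$, and exactly one long edge has a zero of $s_e^0$, which is simple.

Put $p_1=w_{12}^0$ and $p_2=z_{13}^0$, so that $s_{12}^0=h_1p_1$ and $s_{13}^0=h_2p_2$. If $p_1,p_2$ are holomorphic and nonzero along a path to $\xi_0$, we contradict $(*)$.

Suppose $|r_{12}|<|r_{13}|$. Then $s_{12}^0$ is constant. Also $p_1$ is affine, by (\ref{adj}) and $n_{13}>0$. So $h_1$ and $p_1$ are constant, $h_2$ has a zero $\xi_1$, and $p_2$ is a polynomial of degree at most two by (\ref{adj}). Applying $(*)$ at $\xi_1$, where $E=\{13\}$, shows that $p_2$ has a double zero there. Then $p_2$ has no other zero, and we are done.

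Suppose $|r_{12}|=|r_{13}|$. Then $m_2/r_{12}^0+m_3/r_{13}^0$ is constant, and
\[
p_1''=-\delta m_3h_2\lambda_{13}^0,\qquad p_2''=-\delta m_2h_1\lambda_{12}^0,\qquad\delta\in\{0,1\}.
\]
If $\delta=0$, the polynomials $h_1p_1$ and $h_2p_2$ have the same zeros with the same multiplicities. So $p_1$ is proportional to $h_2$, and $p_2$ to $h_1$, and we are done.

Let $\delta=1$. The component of $\Delta$ is a curve with coordinate $h_1/x$. A product of powers of $r_e$ and $z_*w_*$ has size one, and its residue is algebraic over $\C(h_1/x)$. So each $r_e^0$ is algebraic in $\xi$. Consider any branch at a finite point where $h_1h_2=h\neq0$, and move this point to the origin. If one of $r_{12}^0,r_{13}^0$ vanishes there, their leading terms are $m_2c\,\xi^{n/2}$ and $-m_3c\,\xi^{n/2}$, with $c\neq0$ and $n>0$. The case $n=1$ is impossible, since $p_1''$ would then have order $-3/2$ while $p_1$ has order $1$. For $n\neq1$ the two equations give
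\[
m_2^2m_3^2c^5n(n-1)=h\qquad\text{and}\qquad m_2^2m_3^2c^5n(n-1)=-h,
\]
which is absurd. So neither vanishes. Then $p_1'',p_2''$ are bounded, and the differential equations are regular at the point. Thus $p_1,p_2$ are holomorphic and nonzero wherever $h_1h_2\neq0$. This finishes the proof.\fin

\begin{lemma}\label{curve}
The variety $Y$ is a curve.
\end{lemma}
{\bf Proof of Lemma \ref{curve}:}

Suppose $\dim Y\geq2$. Every component of $\Delta$ has positive dimension. Case Ib cannot occur, since it determines a single point $([\hat z],[\hat w])$. By Lemmas \ref{fixed} and \ref{moving}, at every end $\hat z$ or $\hat w$ is a two-point vector $v$. So every component of $\Delta$ is one of the fourteen lines
\[
\{[v]\}\times\mathbb{P}(v^\perp),\qquad \mathbb{P}(v^\perp)\times\{[v]\}.
\]
These lines are pairwise disjoint, because two-point vectors are never orthogonal.

The support of an effective ample divisor on a normal projective variety of dimension at least two is connected \cite[Corollary III.7.9]{hartshorne}. Applied to $\tilde Y$, this shows that $\Delta$ is connected, so it is a single line. But the involution $([z],[w])\mapsto([\overline w],[\overline z])$ fixes the real solution, hence preserves $Y$ and $\Delta$. It exchanges the two families of lines, a contradiction.\fin

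We next record the triangles that can appear as limits. In the following lemma $A$ and $\langle\,,\rangle$ refer to the bodies $1,2,3$ alone.

\begin{lemma}\label{triangle}
Let $z,w\in\C^3$ have center of mass zero, and let $r_e\in\C\setminus\{0\}$ satisfy $r_e^2=z_ew_e$. Suppose that $Az=\lambda z$, and that either $Aw=\lambda w$ or some $z_j=0$. Then $\lambda\neq0$. If some $z_j=0$, then $\langle z,w\rangle\neq0$. If $\lambda^2\langle z,w\rangle^3$ is positive, it belongs to $\Sigma_\Gamma$ for the triangle $\Gamma$.
\end{lemma}
{\bf Proof of Lemma \ref{triangle}:}

Put $I'=\langle z,w\rangle$. The number $\lambda^2I'^3$ is unchanged by rescaling $z$, $w$ and the $r_e$ compatibly.

Let $z_1=0$. Scale so that $z=(0,m_3,-m_2)$ and $r_{12}=1$. The equation $Az=\lambda z$ gives $\lambda_{13}=1$ and $\lambda=m_1+(m_2+m_3)\lambda_{23}$. With $\zeta=r_{13}^2$, a cube root of unity, we find
\[
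I'=m_2+\zeta m_3\neq0,\qquad r_{23}^2=\frac{(m_2+m_3)I'}{m_2m_3},\qquad
\lambda I'^{3/2}=m_1I'^{3/2}\pm\frac{(m_2m_3)^{3/2}}{(m_2+m_3)^{1/2}} .
\]
If $\zeta\neq1$, the last number is not real, so it is nonzero and its square is not positive. If $\zeta=1$, its square is (\ref{con}), which is nonzero by (H).

Let $Aw=\lambda w$. If $z$ and $w$ are independent, then $A=\lambda$ on the plane of centered vectors, so $M\lambda_e=\lambda$ for all three edges. Otherwise scale so that $z=w$, and put $(d_1,d_2,d_3)=(z_{23},z_{31},z_{12})$. The distances are $\epsilon_id_i$, and $Az=\lambda z$ reads
\[
M\epsilon_id_i^{-2}-\lambda d_i=m_i\sum_j\epsilon_jd_j^{-2}.
\]
If $\lambda=0$, then up to a common factor $d_i$ is $m_i^{-1/2}$ times a fourth root of unity, and $\sum d_i=0$ contradicts (H).

So in both cases $\lambda\neq0$, and we may scale to $\lambda=M$. Then
\[
\lambda^2I'^3=\Big(\sum m_jm_kr_{jk}^2\Big)^3\Big/M .
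\]
Either (\ref{quintic}) holds and this is (\ref{eul}), or all $r_e^3=1$. In the latter case the sum is a combination of cube roots of unity with three distinct positive coefficients. Its cube is positive only if the three roots agree, which gives (\ref{lag}).\fin

\begin{lemma}\label{ends}
At every end there is a cluster graph $\Gamma$ such that $|r_e|=1$ for $e\in\Gamma$, $|r_e|>1$ for $e\notin\Gamma$, and $UJ^2\in\Sigma_\Gamma$.
\end{lemma}
{\bf Proof of Lemma \ref{ends}:}

By Lemma \ref{curve}, the end is fixed and residues are complex numbers. Letters refer to Lemma \ref{calculus}. In particular $\Lambda^2\leq L$, and type II does not occur. We shall use the following consequence of (a) and (c):
\begin{equation}\label{outer}
\text{if }\Lambda=1,\ |ZW|\leq1,\text{ and either }|ZW|<1\text{ or }W\text{ is free, then }\dot ZW\to0 .
\end{equation}

{\bf Step 1.} {\it Type {\rm I}: the ratio $\nu=\omega_{34}/\omega_{12}$ is $1$ or $1/2$.}

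Regard $V=u_{13}+u_{14}+u_{23}+u_{24}$ as a function of the six coordinates in (\ref{jacobi}), and put $I_e=\mu_es_e$. From $\mu_e\ddot z_e=2\partial_{w_e}(u_e+V)$ and $\mu_e\ddot w_e=2\partial_{z_e}(u_e+V)$ we get, for $e=12,34$,
\begin{equation}\label{third}
\tfrac12\dddot I_e-\dot u_e=2\big(\dot z_e\partial_{z_e}V+\dot w_e\partial_{w_e}V\big)+\frac{d}{dt}\big(z_e\partial_{z_e}V+w_e\partial_{w_e}V\big).
\end{equation}
We have $\dot I_e=-2(I_e/u_e)\dot u_e$ and $I_e/u_e\to\omega_e^{-2}$. So, if $\dot u_e\neq0$, the left side of (\ref{third}) equals
\[
-\big(1+\sigma(\dot u_e)^2/\omega_e^2+o(1)\big)\dot u_e .
\]

In case Ia, $W$ is free, so $\gamma\to i\omega_{12}$. Then (a) gives $|z_{34}W|=R^{2\nu}$, with $0<\nu\leq1$. In case Ib, $\gamma\to i(\omega_{12}-\omega_{34})$. Assume from now on that $\nu\neq1$. Then in both cases $|\gamma|=1$ and $|z_{34}|<R$.

By (\ref{jacobi}), the leading term of $V$ is, up to a factor of size $1/R$,
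\[
\begin{array}{ll}
(\pm m_3\pm m_4)m_1^{3/2}+i(\pm m_3\pm m_4)m_2^{3/2}&\text{in case Ia},\\[2pt]
\pm(m_1m_3)^{3/2}\pm(m_2m_4)^{3/2}\pm i(m_1m_4)^{3/2}\pm i(m_2m_3)^{3/2}&\text{in case Ib}.
\end{array}
\]
By (H) this is nonzero for all signs. So $|V|=1/R$, and $\sigma=\sigma(V)$ is the residue of $-\gamma/2$. In both cases $z_{12}\partial_{z_{12}}V\sim-V/2$. In case Ib also $w_{34}\partial_{w_{34}}V\sim-V/2$. The other expressions $z_e\partial_{z_e}V$ and $w_e\partial_{w_e}V$ are $o(1/R)$.

Suppose $|\dot u_{12}|>|V|$. Then $\dot u_{34}\sim-\dot u_{12}$, and (\ref{third}) gives $\sigma(\dot u_{12})^2=-\omega_{12}^2=-\omega_{34}^2$. So $\nu=-1$, we are in case Ib, and $\sigma(\dot u_{12})=\pm\sigma$. By (a), $|\dot u_{12}|=|V|^{\pm1}$. This is impossible, since $|V|<|\dot u_{12}|\leq1$.

Hence $\dot u_{12}/V\to B_1$ and $\dot u_{34}/V\to B_2$, where $B_1+B_2=-\sigma$ because $U$ is constant. Equation (\ref{third}) gives
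\[
\Big(1+\frac{\sigma^2}{\omega_{12}^2}\Big)B_1=i\omega_{12}+\frac\sigma2,\qquad
\Big(1+\frac{\sigma^2}{\omega_{34}^2}\Big)B_2=
\begin{cases}0&\text{in case Ia},\\ -i\omega_{34}+\sigma/2&\text{in case Ib}.\end{cases}
\]

In case Ia, $\sigma=-i\omega_{12}/2$. So $B_1=i\omega_{12}$ and $B_2=-i\omega_{12}/2\neq0$. Therefore $\omega_{34}^2=-\sigma^2$, that is, $\nu=1/2$.

In case Ib write $\omega_{12}=p+d$ and $\omega_{34}=p-d$, with $d\neq0$. Then $\sigma=-id$ and
\[
p(p+2d)B_1=i(p+d)^2(p+\tfrac d2),\qquad p(p-2d)B_2=-i(p-d)^2(p-\tfrac d2).
\]
The first equation shows that $p\neq0$. Together they give
\[
(p^2-4d^2)(B_1+B_2)=id(p^2-7d^2),
\]
which contradicts $B_1+B_2=id$.

{\bf Step 2.} {\it Type {\rm III}.}

Here $|z_{12}|=|z_{34}|=|W|=R$. The second equation of (\ref{adj}) still holds. It gives $|\lambda_{13}|R\leq L|w_{12}|$, so $|\lambda_{13}|<L$. Therefore $\ddot z_e/z_e=-M_e\lambda_e+o(L)$ for $e=12,34$. It follows that $\Lambda^2=L$ and, by (a), that $M_{12}\lambda_{12}\sim M_{34}\lambda_{34}$. So $u_{12}$ and $u_{34}$ do not cancel, and $L=1$. Thus (\ref{circ}) holds with $\nu=1$, and $W$ is free.

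{\bf Step 3.} {\it The value of $UJ^2$ for types {\rm I} and {\rm III}.}

We have $\Gamma=\{12,34\}$, and $|ZW|\leq1$ by (\ref{jacobi}). If $|ZW|=1$, then $W$ is free; for type I this follows from (\ref{kepler}) and $|W|\geq1/R$. Let $\hat u_e$ be the residue of $u_e$. By (\ref{gram}), (\ref{circ}) and (\ref{outer}),
\[
U=\hat u_{12}+\hat u_{34},\qquad J=\frac{\hat u_{12}}{\omega_{12}}+\frac{\hat u_{34}}{\omega_{34}},\qquad \hat u_e^3=c_e^3\omega_e^2 .
\]
Hence, for some cube root of unity $\zeta$,
\[
UJ^2=(c_{12}+\zeta\nu^{2/3}c_{34})(c_{12}+\zeta\nu^{-1/3}c_{34})^2 .
\]
If $\zeta=e^{2\pi i/3}$, each of the three factors has argument in $(0,2\pi/3)$, contrary to $UJ^2\geq0$. The conjugate root is excluded in the same way. So $\zeta=1$ and $UJ^2\in\Sigma_\Gamma$.

{\bf Step 4.} {\it Type {\rm IV}: preliminaries.}

Let $z',w'$ be the coordinates of the bodies $1,2,3$ relative to their center of mass. Let $Z,W$ now be the coordinates of body $4$ relative to the same point. Let $A'$ and $U'$ be the matrix and the potential of the triple. Then
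\[
\langle z,w\rangle=\langle z',w'\rangle+\mu ZW
\]
with a new $\mu>0$, and $\|z'\|=|W|=R$, $|Z|<R$, $\hat z_4=0$.

Write $\|w'\|=\rho^2/R$, so that $\rho<R$. Let $\hat w'$ be the residue of $w'$ divided by a largest coordinate. We also write $\hat z$ for $(\hat z_1,\hat z_2,\hat z_3)$. Each of $\hat z,\hat w'$ has at most one pair of equal coordinates. So $\rho$ is the largest size of a side of the triple.

Put $\theta=\max_j|u_{j4}|$. Then $\theta=1/R$ unless $\hat z_j=0$ for some $j\leq3$, and there is at most one such $j$. We have
\[
\ddot z'=-A'z'+F,\qquad \ddot w'=-A'w'+G,
\]
\[
\|F\|,\ |\ddot Z|\leq\theta/R,\qquad\|G\|,\ |\ddot W|\leq\theta^3R .
\]
If $\theta>1/R$, then $\|G\|=\theta^3R$, and hence $\theta^3R\leq L\|w'\|$. So in all cases $\theta^3<L$. Thus the shortest edges are sides of the triple, and $W$ is free whenever $\Lambda^2=L$.

Let $\hat A$ be the residue of $A'/\lambda_e$ for a shortest edge $e$. By (a),
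\[
\hat A\hat z=\lambda\hat z
\]
for some $\lambda\in\C$. Here $\lambda\neq0$ if and only if $\Lambda^2=L$ and $z_*$ is not free. By (e), $\lambda\neq0$ is therefore equivalent to $\Lambda^2=L$.

{\bf Step 5.} {\it Type {\rm IV} with sides of different sizes.}

Every shortest edge has $\hat z_e=0$ or $\hat w'_e=0$. Suppose first that they all have $\hat z_e=0$. Then there is only one, say $12$, and $L=1$, $\lambda=0$, $\theta=1/R$. The other edges contribute $o(1/R)$ to $\ddot w_{12}$, because $|\lambda_{j3}w_{j3}|=|u_{j3}|/R$. Since $|w_{12}|\geq1/R$, we get $\ddot w_{12}\sim-M_{12}\lambda_{12}w_{12}$. So $\Lambda^2=L$, contrary to $\lambda=0$.

Hence some shortest edge, say $23$, has $\hat z_{23}\neq0$, and any other shortest edge has $\hat z_e=0$. Then $\hat A\hat z$ is nonzero and has first coordinate zero. It follows that $\lambda\neq0$ and $\hat z_1=0$, so the coordinates of $\hat z$ are distinct. Thus $23$ is the only shortest edge, $\Lambda=L=1$, and $\Gamma=\{23\}$. Moreover $\sigma(z_{23})=i\omega$, where $M_{23}\lambda_{23}\to\omega^2$.

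Let $Z_1,W_1$ be the coordinates of body $1$ relative to the center of mass of $23$. As $1<\rho<R$,
\[
|\ddot Z_1|\leq\max(R/\rho^3,\theta/R)<R/\rho^2 .
\]
If $|Z_1|\geq R/\rho^2$, then $Z_1$ is free and $|Z_1W|>1$, contrary to (e). So $|Z_1W_1|<1$, and then $|ZW|\leq1$ since $I$ is constant. By (\ref{gram}) and (\ref{outer}), $J=U/\omega$. Also $U^3=c_{23}^3\omega^2$. Thus $UJ^2=c_{23}^3$.

{\bf Step 6.} {\it Type {\rm IV} with all sides of size $\rho$.}

Now $\rho\leq1$. After rescaling, $\hat z$, $\hat w'$ and the leading coefficients of the three distances form a complex triangle with matrix $\hat A$. If no $\hat z_j$ vanishes, then $\|G\|<L\|w'\|$, and $\hat A\hat w'=\lambda'\hat w'$ for some $\lambda'$. If $\Lambda^2<L$, then $\lambda=0$, and also $\lambda'=0$ when it is defined. This contradicts Lemma \ref{triangle}. So $\Lambda^2=L$, $\lambda\neq0$, and $W$ is free.

Suppose $\rho=1$. Then $\Gamma$ is the triangle. The largest coordinates of $z'$ and $w'$ have $\sigma=i\omega$ and $\sigma=-i\omega$ respectively, for some $\omega\ne0$. So $\lambda'=\lambda$ when $\lambda'$ is defined. Let $\langle z',w'\rangle\to I'$. Then $|ZW|\leq1$, and (\ref{newton}), (\ref{gram}) and (\ref{outer}) give $U=\omega^2I'$ and $J=\omega I'$. Hence $UJ^2=\omega^4I'^3$ is nonzero, and so positive. It lies in $\Sigma_\Gamma$ by Lemma \ref{triangle}.

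It remains to exclude $\rho<1$. In that case $|U'|\leq\max(1,\theta)<1/\rho$. So $\langle\hat A\hat z,\hat w'\rangle=0$, and therefore $\langle\hat z,\hat w'\rangle=0$. By Lemma \ref{triangle} no $\hat z_j$ vanishes, so $\theta=1/R$. As $W$ is free and $\Lambda>1$, (d) applies, with $|T|=\rho^{3/2}$. Let $a$ and $a'$ be the values of $a(\cdot)$ on the largest coordinates of $z'$ and $w'$. Then $a+a'=4/3$. Also $R^2=|T|^{a+a(W)}$ with $a(W)\in\{0,1\}$. So $a<0$ and $a'>1$.

Put
\[
g_{00}=\langle z',w'\rangle,\quad g_{10}=\langle\dot z',w'\rangle,\quad g_{01}=\langle z',\dot w'\rangle,\quad g_{11}=\langle\dot z',\dot w'\rangle .
\]
The first three are $O(\Lambda\rho^2)$, so they tend to $0$. By (\ref{gram}), $\mu ZW\to I$, $\mu\dot ZW\to iJ$ and $\mu Z\dot W\to-iJ$. Hence $\mu\dot Z\dot W\to\eta$, where $\eta=J^2/I\geq0$, and $g_{11}\to U-\eta$.

The equations of motion give $\dot g_{10},\dot g_{01}=g_{11}-U'+o(1)\to-\eta$. By (d), $T\dot f\sim a(f)f$ for nonzero $f\in\K$ with $|f|\neq1$. Consequently
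\begin{equation}\label{gs}
g_{10},\ g_{01}=-\eta T+o(|T|),\qquad g_{00}=-\eta T^2+o(|T|^2).
\end{equation}

Complete $\hat z$ to a constant basis $\hat z,v$ of the plane of centered vectors. Write
\[
z'=x_1\hat z+x_2v,\qquad y_1=\langle\hat z,w'\rangle,\qquad y_2=\langle v,w'\rangle .
\]
Then $g_{00}=x_1y_1+x_2y_2$, with $a(x_1)=a$ and $a(y_2)=a'$, and both products are $o(|T|^{4/3})$.

Suppose one of the products has size $|T|^n$ with $4/3<n<2$. Then $x_2y_2\sim-x_1y_1$ by (\ref{gs}), and
\[
Tg_{10}=T\dot x_1y_1+T\dot x_2y_2\sim(4/3-n)\,x_1y_1,
\]
contrary to (\ref{gs}). So both products are $O(|T|^2)$. Since $T\dot x_1-ax_1=o(|x_1|)$ and $T\dot y_2-a'y_2=o(|y_2|)$, we conclude that
\[
\langle T\dot z'-az',\ T\dot w'-a'w'\rangle=o(|T|^2).
\]
Expanding the left side by (\ref{gs}) gives $U=(1-a)(1-a')\eta\leq0$, which is false.\fin

\section{The Proofs of Main Results}

{\bf Proof of Theorem \ref{explicit}:}

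By (\ref{virial}), $UJ^2=-2HJ^2$. By Lemma \ref{ends}, it suffices to find two ends with different graphs.

Suppose that all ends have the same graph $\Gamma$. Since $r_e^2=z_ew_e$, the function $r_e$ on the complete curve $\tilde Y$ can have poles only at the ends. For $e\in\Gamma$ it has no pole there either, so it is constant. Hence
\[
\sum_{e\notin\Gamma}u_e=U-\sum_{e\in\Gamma}u_e
\]
is constant. This sum vanishes at every end, and there is at least one end. But it is positive on the real solution, a contradiction.\fin

{\bf Proof of Corollary \ref{zero}:}

A relative equilibrium has $J\neq0$ by (\ref{virial}). Any other solution with constant $I$ has $J\neq0$ by Theorem \ref{explicit}, because the sets $\Sigma_\Gamma$ consist of positive numbers.\fin

{\bf Proof of Theorem \ref{generic}:}

All the values in Section 2 are homogeneous of degree five in the masses. So the positive masses for which (H) fails, or two of the sets $\Sigma_\Gamma$ meet, form a semialgebraic cone defined over $\mathbb{Q}$. It suffices to show that this cone has empty interior, for it then lies in the zero set of a polynomial $P$ as stated.

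Suppose it has interior points. Then on some open set of masses there is a positive analytic function $\varphi$ which is given both by one formula of Section 2 for a graph $\Gamma$ and by one formula for another graph $\Gamma'$. If (\ref{eul}) is used, we may assume that the signs are fixed and that the $d_i$ are analytic in the masses.

We claim that a function given by a formula for $\Gamma$ depends on the mass of every vertex of $\Gamma$. For one or two edges this holds because $c_e$ increases strictly with each of its two masses. For (\ref{lag}) and (\ref{con}) it is clear from the formulas.

For (\ref{eul}), let $x$ be the centered complex collinear configuration with differences $d_i$ and distances $\epsilon_id_i$. Let $I'$ and $U'$ be its moment of inertia and potential. Equations (\ref{quintic}) say that $Ax=Mx$. So $U'=MI'$, and $x$ is a critical point of $I'U'^2$ with critical value $\varphi$. Therefore
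\[
\frac{\partial\varphi}{\partial m_3}=U'^2\,\Psi,\qquad
\Psi=\Big(\frac{m_1d_2-m_2d_1}{M}\Big)^2+\frac{2\epsilon_2m_1}{Md_2}+\frac{2\epsilon_1m_2}{Md_1}.
\]
By (\ref{quintic}),
\[
\frac{m_i}{M}=\frac{\epsilon_id_i^{-2}-d_i}{\sum_j\epsilon_jd_j^{-2}} .
\]
Thus $\Psi$ is a rational function of $(d_1,d_2)$. The values of $(d_1,d_2)$ which occur are Zariski dense, because they determine two independent mass ratios. As $d_1$ tends to $0$, $\Psi$ tends to $d_2^2+2\epsilon_2/d_2$, so $\Psi$ is not identically zero. Since $U'\neq0$, the function $\varphi$ depends on $m_3$, and by symmetry on $m_1$ and $m_2$. This proves the claim.

It follows that $\Gamma$ and $\Gamma'$ have the same vertices. Being different, both must be pairs of disjoint edges, say $\{12,34\}$ and $\{13,24\}$. The two expressions (\ref{twobin}) then agree for all positive masses, by analyticity. Letting $m_1$ tend to $0$ gives $c_{34}^3=c_{24}^3$ identically, which is false.\fin

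\begin{thebibliography}{99}
\bibitem{albouy} A. Albouy, Integral manifolds of the $N$-body problem, Invent. Math. 114 (1993), 463--488.
\bibitem{ak} A. Albouy and V. Kaloshin, Finiteness of central configurations of five bodies in the plane, Ann. of Math. 176 (2012), 535--588.
\bibitem{dps} F. Diacu, E. P\'erez-Chavela and M. Santoprete, Saari's conjecture for the collinear $n$-body problem, Trans. Amer. Math. Soc. 357 (2005), 4215--4223.
\bibitem{hartshorne} R. Hartshorne, Algebraic Geometry, Springer, 1977.
\bibitem{mccord} C. McCord, Saari's conjecture for the planar three-body problem with equal masses, Celestial Mech. Dynam. Astronom. 89 (2004), 99--118.
\bibitem{mc} A. Mitra and P. M. Cao, Saari's conjecture for four equal masses in the plane, arXiv:2612.01111.
\bibitem{moeckel1} R. Moeckel, A computer-assisted proof of Saari's conjecture for the planar three-body problem, Trans. Amer. Math. Soc. 357 (2005), 3105--3117.
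\bibitem{moeckel2} R. Moeckel, A proof of Saari's conjecture for the three-body problem in $\mathbb{R}^d$, Discrete Contin. Dyn. Syst. Ser. S 1 (2008), 631--646.
\bibitem{roberts} G. E. Roberts, Some counterexamples to a generalized Saari's conjecture, Trans. Amer. Math. Soc. 358 (2006), 251--265.
\bibitem{rm} G. E. Roberts and L. Melanson, Saari's conjecture for the restricted three-body problem, Celestial Mech. Dynam. Astronom. 97 (2007), 211--223.
\bibitem{saari} D. G. Saari, On bounded solutions of the $n$-body problem, in: Periodic Orbits, Stability and Resonances, Reidel, 1970, 76--81.
\bibitem{ss} T. Schmah and C. Stoica, Saari's conjecture is true for generic vector fields, Trans. Amer. Math. Soc. 359 (2007), 4429--4448.
\bibitem{tibboel} P. Tibboel, A proof of Saari's conjecture, arXiv:2212.09718.
\bibitem{yz} X. Yu and S. Zhang, Saari's conjecture for elliptical type $N$-body problem and an application, arXiv:1308.2376.
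\bibitem{zhou} Q. Zhou, Equilibrium finiteness and Saari's conjecture for the planar circular restricted $N$-body problem, arXiv:2611.33570.
\end{thebibliography}

\end{document}
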